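\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title{Strong contraction and generating sets of the mapping class group}
\author{Claude}
\date{Autonomous unpublished manuscript}

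\begin{abstract}
We show that the mapping class group of every finite type surface of complexity at least two has a finite generating set for which no element is strongly contracting, and another for which every pseudo-Anosov element is. The first can be obtained by adding two elements to any finite generating set, and contraction then fails logarithmically along every pseudo-Anosov axis. For the second, all geodesics have quasi-geodesic shadows in the curve graph, and the group has purely exponential growth.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a connected orientable surface of genus $g$ with $p$ punctures, and assume that its complexity $\xi(S)=3g-3+p$ is at least $2$. Let $G$ be its mapping class group, either the full (orientation preserving) group or the pure one. The work of Masur and Minsky \cite{MM1,MM2} describes every word metric on $G$ up to quasi-isometry, in terms of the curve graph $\calC(S)$ and the curve graphs of subsurfaces. This paper concerns two properties of a word metric that such a description does not determine: whether the shadows of geodesics in $\calC(S)$ are quasi-geodesics, and whether pseudo-Anosov axes are strongly contracting.

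\begin{definition}
A subset $A$ of a metric space is \emph{strongly contracting} if the closest point projections to $A$ of balls disjoint from $A$ have uniformly bounded diameter. An element $\phi$ of infinite order is strongly contracting if $\langle\phi\rangle$ is an undistorted, strongly contracting subset of the Cayley graph. Following \cite{RV}, a map $\Proj$ from the space to $A$ is a \emph{projection map} if there are $d_1,d_2$ with $d(\Proj(x),a)\le d_1\,d(x,a)+d_2$ for all $x$ and all $a\in A$. Closest point projections are examples.
\end{definition}

In every word metric, pseudo-Anosov axes satisfy a weaker form of contraction \cite{Be,DR}. Arzhantseva, Cashen and Tao \cite{ACT} asked whether they are strongly contracting. Rafi and Verberne \cite{RV} showed that this can fail. For the pure mapping class group of the five-times punctured sphere, they found a generating set and one pseudo-Anosov element whose axis receives projections of diameter $\log r$ from disjoint balls of radius $r$. They also found geodesics whose shadows are not uniform quasi-geodesics. (For the dependence of strong contraction on the generating set in small cancellation groups, see \cite{ACGH}.)

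In the other direction, Calvez and Wiest \cite{CW} proved strong contraction for braid groups modulo their centers, with Garside generators. Sisto and Zalloum \cite{SZ} proved it for an action of $G$ on an injective metric space, which is not a Cayley graph. Several consequences of strong contraction have since been established for word metrics by other means, including genericity of pseudo-Anosov elements \cite{Ch} and growth tightness \cite{DMZ,DY2}. Two questions remained, and are recorded as open by Ding and Yang \cite[\S1.3]{DY1}. Does \emph{every} Cayley graph of $G$ have a strongly contracting element? Does \emph{some} Cayley graph of $G$ have one? We answer both, for all surfaces.

\begin{theorem}\label{Thm:None}
Every finite generating set of $G$ is contained in a finite generating set $\calS_n$ with the following property. Let $\phi\in G$ be any pseudo-Anosov element and let $A\subset G$ be at finite Hausdorff distance from $\langle\phi\rangle$. Then there are $c>0$ and a sequence of $\calS_n$--balls $B_k$ disjoint from $A$, with radii $r_k\to\infty$, such that every projection map $\Proj\colon G\to A$ satisfies
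\[
\limsup_{k\to\infty}\frac{\diam \Proj(B_k)}{\log r_k}\ge c .
\]
In particular, no element of $G$ is strongly contracting with respect to $\calS_n$. Unless $G$ is the pure group of a punctured sphere, it suffices to add two generators.
\end{theorem}

The conclusion also holds for the generating sets of \cite{RV} themselves, for every value $n\ge2$ of their parameter. In \cite{RV} the generating set is chosen after $d_1$ and $d_2$, and the lower bound holds for all $k$. Here one generating set serves all $\phi$ and all projection maps, and the bound holds along a subsequence. The logarithmic rate is optimal, by the upper bound in \cite[\S5]{RV}.

\begin{theorem}\label{Thm:All}
Every finite index subgroup of the full mapping class group has a finite generating set $\calT$ such that:
\begin{enumerate}
\item the shadows in $\calC(S)$ of $\calT$--geodesics are re-parametrized quasi-geodesics, with uniform constants;
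\item every Morse quasi-geodesic is strongly contracting, with a constant depending only on its Morse gauge and its quasi-geodesic constants.
\end{enumerate}
In particular, every pseudo-Anosov element is strongly contracting with respect to $\calT$.
\end{theorem}

Yang \cite{Ya2} proved that a non-elementary group with a strongly contracting element in its Cayley graph has purely exponential growth. This gives the following.

\begin{corollary}
There are $\omega,C>0$ such that the number of elements of $\calT$--length at most $r$ lies between $e^{\omega r}/C$ and $Ce^{\omega r}$ for all $r\ge0$.
\end{corollary}

For an arbitrary generating set this is known up to a polynomial factor \cite{DY1}. We do not decide whether that factor can always be removed. The assumption $\xi(S)\ge2$ is needed in Theorem~\ref{Thm:None}, since the remaining mapping class groups are virtually free.

\subsection*{Outline of proof}
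For Theorem~\ref{Thm:None} we use the generators $a^nb^{-1}$ of Rafi and Verberne, where $a$ and $b$ are commuting twists. These convert a large twist about one curve into a smaller twist about a disjoint curve. The word lengths in \cite{RV} are certified by a homomorphism to $\ZZ$, which does not exist in general. In Section~\ref{Sec:Length} we show that a quasimorphism suffices, and that a large twist can be carried along any element of $G$ at a bounded extra cost. Section~\ref{Sec:Log} deduces the theorem.

For Theorem~\ref{Thm:All} we first work in a graph $X$ with several orbits of vertices. It is built in Section~\ref{Sec:Graph} by induction on subsurfaces, in the spirit of the hierarchies of \cite{MM2}, so that changing subsurface is far more expensive than moving inside one. The main point is that paths can be rearranged with an additive error, where the distance formula would give a multiplicative one. Section~\ref{Sec:Contract} proves strong contraction in $X$. In Section~\ref{Sec:Cayley} we turn $X$ into a Cayley graph by identifying its orbits of vertices along long generic elements.

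\section{Estimating word length with a quasimorphism}\label{Sec:Length}

We write $D_\alpha$ for the Dehn twist about a curve $\alpha$. A \emph{homogeneous quasimorphism} is a function $q\colon G\to\RR$ with $q(f^k)=kq(f)$ whose defect $\Delta=\sup|q(fh)-q(f)-q(h)|$ is finite. It is invariant under conjugation and additive on commuting elements. For every Dehn twist there is a homogeneous quasimorphism of $G$ that does not vanish on it \cite[Theorem A]{BBF}; see also \cite{EK}.

\begin{lemma}\label{Lem:Twists}
There are powers of Dehn twists $a_1,\dots,a_r$, with $r\ge2$, a connected graph on $\{1,\dots,r\}$ and a homogeneous quasimorphism $q$ such that:
\begin{enumerate}
\item $a_i$ and $a_j$ commute if $i$ and $j$ are adjacent;
\item the centralizers of the $a_i$ generate $G$;
\item $q(a_i)=1$ for all $i$, and $q$ restricts to a homomorphism on $\langle a_1,\dots,a_r\rangle$.
\end{enumerate}
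Unless $G$ is the pure group of a punctured sphere, we can take $r=2$.
\end{lemma}

\begin{proof}
Suppose $g\ge1$. The standard family of twists generating the pure group \cite[\S4.4]{FM}, \cite{LP} contains a nonseparating curve $\alpha$ that meets just one other curve $\gamma$ of the family, and meets it once. In the full group, the stabilizer of $\alpha$ realizes every permutation of the punctures. So in both cases $G$ is generated by $D_\gamma$ and the centralizer of $D_\alpha$. We take $a_1=D_\alpha$ and $a_2=D_\beta$, where $\beta$ is disjoint from $\alpha\cup\gamma$, and it remains to arrange $q(a_1)=q(a_2)=1$.

If $g\ge2$, choose $\beta$ nonseparating. Then $a_1$ and $a_2$ are conjugate, and any $q$ with $q(a_1)=1$ will do. If $g=1$, let $\beta$ be the boundary of a neighborhood of $\alpha\cup\gamma$. It is essential because $p\ge2$. Filling in the punctures and pulling back the Rademacher quasimorphism of $\mathrm{SL}_2(\ZZ)$ gives $q_1$ with $q_1(a_1)\ne0=q_1(a_2)$. Choose $q_2$ with $q_2(a_2)\ne0$, and let $q$ be a suitable linear combination of $q_1$ and $q_2$.

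Suppose $g=0$, so that $p\ge5$. The full group is generated by the usual half twists $\sigma_1,\dots,\sigma_{p-1}$. Take the conjugate twists $a_1=\sigma_1^2$ and $a_2=\sigma_4^2$. Then $\sigma_2$ commutes with $a_2$, and every other $\sigma_i$ commutes with $a_1$.

In the pure group of a sphere, every twist has infinite order in the abelianization. This is seen by filling in all but two punctures on each side of the curve. Choose a finite connected subgraph of $\calC(S)$ whose twists generate $G$, and a homomorphism to $\ZZ$ that vanishes on none of these twists. Let the $a_i$ be powers of them on which it takes a common nonzero value, and rescale it to obtain $q$.
\end{proof}

Let $\calS$ be any finite generating set of $G$. Fix an integer $n\ge2$ with
\[
n-1\ \ge\ \max_{s\in\calS}|q(s)|+2\Delta ,
\]
and put
\[
s_{i,j}=a_i^{n}a_j^{-1},\qquad \calS_n=\calS\cup\{s_{i,j} : i\text{ adjacent to }j\}.
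\]
The generating sets of \cite{RV} are the special case in which $\calS=\{a_1,\dots,a_5\}$ consists of their five twists and $q$ is their homomorphism. In this section and the next, $\norm{\cdot}$ and $d$ refer to $\calS_n$, and $a=a_1$.

\begin{lemma}\label{Lem:Twist-Length}
There is $C$ such that, for all integers $t\ge0$,
\[
\frac{t}{n-1}\le\norm{a^t}\le\frac t{n-1}+C.
\]
\end{lemma}

\begin{proof}
Write a shortest word for $f\in G$ as $u_0g_1u_1\cdots g_ku_k$, where $g_i\in\calS^{\pm1}$ and each $u_i$ is a word in the $s_{i,j}^{\pm1}$. Since $q(s_{i,j})=n-1$, part (3) of Lemma~\ref{Lem:Twists} bounds $|q(u_i)|$ by $n-1$ times the length of $u_i$. Hence
\[
|q(f)|\le\sum|q(u_i)|+\sum\big(|q(g_i)|+2\Delta\big)\le(n-1)\norm f .
\]
This gives the lower bound. For the upper bound, if $j$ is adjacent to $1$ then $a^{n^2-1}=s_{1,j}^{\,n}s_{j,1}$, a word of length $(n^2-1)/(n-1)$.
\end{proof}

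\begin{lemma}\label{Lem:Carry}
For every $\phi\in G$ there are integers $J,L\ge1$ such that, for all $k,m\ge1$ and $M=n^{Jk}m$,
\[
\norm{a^{M}\phi^ka^{-m}}\le\frac{M-m}{n-1}+kL .
\]
\end{lemma}

\begin{proof}
Write $\phi=c_1\cdots c_l$ with $c_t$ commuting with $a_{i_t}$, and let $L=\sum\norm{c_t}+1$. Choose a closed walk in the graph of Lemma~\ref{Lem:Twists}, based at $1$ and of length $J\ge1$, that visits $i_1,\dots,i_l$ in this order. We move the power $a^M$ to the right through $\phi^k$ by following this walk $k$ times. At a step from $i$ to $j$ we use
\[
a_i^{nu}=s_{i,j}^{\,u}\,a_j^{u},
\]
and at the visit to $i_t$ we commute the current power of $a_{i_t}$ past $c_t$. At the end the power is $a^m$. The number of letters $s_{i,j}$ produced is $M/n+M/n^2+\dots+m=(M-m)/(n-1)$, and the $c_t$ contribute at most $kL$.
\end{proof}

\section{The logarithmic lower bound}\label{Sec:Log}

Fix $\phi$ and $A$ as in Theorem~\ref{Thm:None}. Let $\alpha$ be the twisting curve of $a$. For $x\in G$, let $\Pi(x)$ be a power of $\phi$ for which $\Pi(x)\alpha$ is closest to $x\alpha$ in $\calC(S)$. The $\phi$--orbit of $\alpha$ is a quasi-geodesic in a hyperbolic space \cite{MM1}. So $\Pi$ is coarsely Lipschitz, it moves points of $\langle\phi\rangle$ a bounded amount, and $\norm{\phi^k}\ge\sigma k$ for some $\sigma>0$. The weak contraction theorem \cite[Theorem 4.2]{DR} gives $B$ such that
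\[
d(x,y)\le d(x,\langle\phi\rangle)/B\quad\Longrightarrow\quad d(\Pi (x),\Pi (y))\le B .
\]

\begin{lemma}\label{Lem:Track}
There is $C$ such that, for $k\in\ZZ$ and $t\ge0$, every point of $A$ closest to $\phi^ka^{-t}$ is within $C\log(t+2)$ of $\phi^k$. Consequently
\[
d(\phi^ka^{-t},A)\ge\frac t{n-1}-C\log(t+2).
\]
\end{lemma}

\begin{proof}
Let $x=\phi^ka^{-t}$ and let $v\in A$ be closest to $x$. Then $d(x,v)=O(t+1)$. Subdivide a geodesic from $x$ to $v$ so that each piece covers a small fixed fraction of the remaining length, except for a last piece of bounded length. There are $O(\log(t+2))$ pieces, and $\Pi$ changes by a bounded amount on each. So $v$ is within $O(\log(t+2))$ of $\Pi(x)$. Since $x\alpha=\phi^k\alpha$, the point $\Pi(x)$ is boundedly close to $\phi^k$. The second statement follows from the first and Lemma~\ref{Lem:Twist-Length}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:None}]
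For $x\in G$ let $B_x$ be the closed ball about $x$ of radius $d(x,A)-1$, which is disjoint from $A$. Take $J,L$ from Lemma~\ref{Lem:Carry} and $C$ from Lemma~\ref{Lem:Track}. Fix an integer $N$ with $N/(n-1)>L+CJ\log n+1$. For large $k$, put $m=Nk$, $M=n^{Jk}m$, and
\[
w_k=a^{-M},\qquad y_k=a^{-m},\qquad z_k=\phi^ka^{-m}.
\]
By Lemmas~\ref{Lem:Twist-Length} and~\ref{Lem:Carry}, both $y_k$ and $z_k$ are within $(M-m)/(n-1)+kL$ of $w_k$. By Lemma~\ref{Lem:Track},
\[
d(w_k,A)\ge\frac M{n-1}-CJk\log n-O(\log k).
\]
Our choice of $N$ therefore gives $y_k,z_k\in B_{w_k}$ for large $k$.

Let $\Proj$ be a projection map. The ball $B_{y_k}$ contains a point $y_k'$ adjacent to a point of $A$ closest to $y_k$. By Lemma~\ref{Lem:Track}, $\Proj(y_k')$ is within $d_1+d_2+O(\log k)$ of the identity. In the same way, $B_{z_k}$ contains a point $z_k'$ with $\Proj(z_k')$ within $d_1+d_2+O(\log k)$ of $\phi^k$. Consecutive points of the list $y_k',y_k,z_k,z_k'$ lie in $B_{y_k}$, $B_{w_k}$ and $B_{z_k}$ respectively. Hence
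\[
\diam\Proj(B_{y_k})+\diam\Proj(B_{w_k})+\diam\Proj(B_{z_k})\ge\sigma k-O(\log k)-2(d_1+d_2).
\]
All three radii tend to infinity, and their logarithms are at most $C'k$ for some $C'$. Listing all these balls in one sequence proves the estimate, with $c=\sigma/(3C')$.

Finally, an element of infinite order that is not pseudo-Anosov has a power lying in an undistorted copy of $\ZZ^2$. It is therefore not Morse, and so not strongly contracting.
\end{proof}

\section{A graph adapted to subsurfaces}\label{Sec:Graph}

From now on $G$ is the full mapping class group.

\subsection*{Domains}
A \emph{domain} is an isotopy class of connected essential subsurfaces other than a pair of pants. We include $S$ itself, and annuli about curves, which have complexity $0$. We write $\partial Y$ for the boundary multicurve of $Y$, which is the core if $Y$ is an annulus. We write $W\sqsubseteq Y$ if $W$ is isotopic into $Y$. In particular the annuli about the curves of $\partial Y$ are subdomains of $Y$. A proper subdomain has smaller complexity. Let $G_Y$ be the group generated by the twists about curves in $Y$, including those of $\partial Y$.

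Two domains are \emph{nested} if one is a subdomain of the other. They are \emph{disjoint} if they are not nested and have disjoint representatives, and otherwise they \emph{overlap}. If $W$ and $Y$ are disjoint, then $G_W$ preserves $Y$ and commutes with $G_Y$. A curve \emph{cuts} a domain if it cannot be isotoped off it. If two domains overlap, the boundary of each cuts the other.

Fix a complete marking $\mu$. For $x,y\in G$, let $d_Q(x,y)$ be the diameter of the subsurface projection of $x\mu\cup y\mu$ to $\calC(Q)$. We use the same notation with curves that cut $Q$ in place of markings. Disjoint curves have boundedly close projections, and for a fixed curve $c$ the numbers $d_Q(1,c)$ are bounded independently of $Q$. We need the following facts.

\begin{itemize}
\item[(F1)] For every large threshold, the word length of $x$ is comparable, up to multiplicative and additive constants, to the sum of those $d_Q(1,x)$ that exceed the threshold \cite[Theorem 6.12]{MM2}.
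\item[(F2)] If $Q$ is a proper subdomain of $Y$ and all vertices of a geodesic in $\calC(Y)$ cut $Q$, then the projection of that geodesic to $Q$ has uniformly bounded diameter \cite[Theorem 3.1]{MM2}.
\item[(F3)] If $Q$ and $Q'$ overlap, then $\min\{d_Q(\partial Q',x),d_{Q'}(\partial Q,x)\}$ is uniformly bounded \cite{Be}.
\item[(F4)] For each $Y$, the numbers $d_Q(1,f)$ with $f\in G_Y$ and $Q\not\sqsubseteq Y$ are bounded.
\end{itemize}
To see (F4), take a finite set of curves consisting of $\partial Y$ and curves filling the complementary components of $Y$. They are fixed by $f$, and one of them, say $c$, cuts $Q$. Then $d_Q(1,f)\le d_Q(1,c)+d_{f^{-1}Q}(c,1)$.

\subsection*{Sequences}
Additive errors will be controlled by arguing with sequences of counterexamples. Fix a nonprincipal ultrafilter on $\mathbb N$, and write $H^*$ for the ultrapower of a set $H$. Thus elements of $H^*$ are sequences in $H$, and statements about them are meant to hold for almost every index. A sequence is \emph{standard} if it is constant. A sequence of nonnegative numbers is \emph{finite} if it is bounded, and \emph{infinite} otherwise. We write $u\preceq v$ if $u\le v+C$ for some constant $C$. By (F1), an element $x\in G^*$ is standard if $d_Q(1,x)$ is finite for every sequence of domains $Q$. The number of factors in a product is always an ordinary integer.

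\begin{proposition}\label{Prop:Lengths}
For every domain $Y$ there is a connected, locally finite graph $X_Y$, with a free cocompact action of $G_Y$ and a base vertex $o_Y$, such that the functions $\ell_Y(f)=d(o_Y,fo_Y)$ have the following properties.
\begin{itemize}
\item[(L1)] For each $g\in G$, the difference $\ell_{gY}(gfg^{-1})-\ell_Y(f)$ is bounded for $f\in G_Y$.
\item[(L2)] For each $W\sqsubseteq Y$, the difference $\ell_Y-\ell_W$ is bounded above on $G_W$.
\item[(L3)] If $f\in G_Y^*$ and $d_Y(1,f)$ is finite, then $f=f_1\cdots f_kg$, where $g\in G_Y$ is standard, $f_i\in G_{W_i}^*$ for standard proper subdomains $W_i$ of $Y$, and $\sum\ell_{W_i}(f_i)\preceq\ell_Y(f)$.
\end{itemize}
\end{proposition}

The proof is by induction on complexity and occupies the rest of this section. For an annulus about $\alpha$, let $X_Y$ be a line, with $\ell_Y(D_\alpha^k)=|k|$. The three properties are clear, with no factors $f_i$ in (L3). Now fix a non-annular domain $Y$, and assume the proposition for all domains of smaller complexity.

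\subsection*{The alphabet}
To obtain (L1) we work in a finite extension of $G_Y$. Let $\bar Y$ be the union of $Y$ with a regular neighborhood of the multicurve $\partial Y$. No complementary component of $\bar Y$ is a disk, a once-punctured disk or an annulus. So the mapping class group of $\bar Y$ relative to its boundary embeds in $G$ \cite[Theorem 3.18]{FM}, and it contains $G_Y$. Mark one point on each boundary component of $\bar Y$. Consider the homeomorphisms of $\bar Y$ that preserve $Y$ and the marked set and extend to orientation preserving homeomorphisms of $S$. Let $\hG_Y$ be the group they form, up to isotopy fixing the marked points. Then $G_Y$ is a normal subgroup of finite index in $\hG_Y$. Moreover, each element of $\hG_Y$ acts on $G_Y$ and on the subdomains of $Y$ in the same way as some element of the stabilizer of $Y$ in $G$, and conversely. Note that $\hG_S=G$.

For a vertex $u$ of $\calC(Y)$, let $\calD(u)$ consist of the components of $Y\setminus u$ that are not pairs of pants, together with the annuli about $u$ and about the curves of $\partial Y$. This set has bounded size. The groups $G_W$ with $W\in\calD(u)$ commute, and their product has finite index in the stabilizer of $u$ in $\hG_Y$. Every subdomain of $Y$ not cut by $u$ is a subdomain of a member of $\calD(u)$.

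Choose a finite set $\calC_0$ of representatives for the $G_Y$--orbits of vertices of $\calC(Y)$, and let $\calW=\bigcup_{u\in\calC_0}\calD(u)$. Choose a finite symmetric generating set $\calB$ of $\hG_Y$. A \emph{letter} is either an element of $\calB$, which has weight $0$, or a pair $(W,f)$ with $W\in\calW$ and $f\in G_W$, which represents $f$ and has weight $\ell_W(f)$. A word $w$ has $|w|$ letters and total weight $\wt(w)$.

Fix a vertex $c$ of $\calC(Y)$, and put $|h|_Y=d_{\calC(Y)}(c,hc)$ for $h\in\hG_Y$. There is $K_0$ such that
\begin{equation}\label{Eq:Relative}
\begin{gathered}
\text{every letter moves $c$ by at most $K_0$, and}\\
\text{every $h\in \hG_Y$ is represented by a word with at most $K_0(|h|_Y+1)$ letters.}
\end{gathered}
\end{equation}
The first statement holds because each $G_W$ fixes a vertex of $\calC(Y)$. The second is the usual \v Svarc--Milnor argument. There are finitely many orbits of edges in $\calC(Y)$, and each element of the stabilizer of a vertex in $\calC_0$ is a product of boundedly many letters.

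\subsection*{Reduced expressions}
An \emph{expression} for $h\in\hG_Y^*$ is a factorization
\[
h=f_1\cdots f_k\,g,
\]
where $g\in\hG_Y$ is standard and $f_i\in G_{W_i}^*$ for standard proper subdomains $W_i$ of $Y$. Its \emph{cost} is $\sum\ell_{W_i}(f_i)$. If standard elements occur between the $f_i$, we can move them to the right using $gf=(gfg^{-1})g$. By (L1) this changes the cost by a finite amount, and it preserves the complexities of the domains. In particular, a sequence of words $w$ of bounded length gives an expression of cost $\preceq\wt(w)$.

To an expression, associate the list of the numbers of its factors of each complexity, starting with the highest, and order these lists lexicographically. Given an expression for $h$, consider all expressions for $h$ whose cost is $\preceq$ the given cost, and choose one with the least list. We call it \emph{reduced}. For a reduced expression we write
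\[
x_i=f_1\cdots f_i,\qquad Q_i=x_{i-1}W_i=x_iW_i .
\]
The next lemma uses (F3) in the way familiar from \cite{CLM}.

\begin{lemma}\label{Lem:Reduced}
A reduced expression has the following properties.
\begin{enumerate}
\item The domains $W_i$ and $W_{i+1}$ are not nested. If they are disjoint, exchanging $f_i$ and $f_{i+1}$ gives a reduced expression in which $Q_i$ and $Q_{i+1}$ are exchanged.
\item If $j<i\le l$, then $d_{Q_i}(x_j,x_l)$ is infinite.
\end{enumerate}
\end{lemma}

\begin{proof}
If $W_i$ and $W_{i+1}$ were nested, (L2) would let us merge $f_if_{i+1}$ into one factor supported on the larger domain, which lowers the list. The rest of (1) is immediate.

Each $d_{Q_i}(x_{i-1},x_i)=d_{W_i}(1,f_i)$ is infinite. Otherwise (L3) would replace $f_i$ by factors of smaller complexity and a standard element, again lowering the list.

We now show, by induction on $l-i$, that $d_{Q_i}(x_i,x_l)$ is finite for $l\ge i$. Let $s$ be the first index in $(i,l]$ for which $W_s$ is not disjoint from $W_i$. If there is none, the claim follows from (F4). Otherwise $Q_i=x_{s-1}W_i$, and $d_{Q_i}(x_i,x_{s-1})$ is finite by (F4). We can commute $f_i$ until it is next to $f_s$, so by (1) the domains $W_i$ and $W_s$ overlap. They are standard, so
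\[
d_{Q_i}(x_{s-1},\partial Q_s)\quad\text{and}\quad d_{Q_s}(x_{s-1},\partial Q_i)
\]
are finite. By induction $d_{Q_s}(x_s,x_l)$ is finite, so $d_{Q_s}(\partial Q_i,x_l)$ is infinite. By (F3), $d_{Q_i}(\partial Q_s,x_l)$ is finite, and the claim follows.

The same argument, read from right to left, shows that $d_{Q_i}(x_j,x_{i-1})$ is finite for $j<i$. This proves (2).
\end{proof}

\subsection*{Rearranging words}
In the following lemma it is essential that $K$ does not depend on $L$, and that the error in the weight is additive.

\begin{lemma}\label{Lem:Rearrange}
There is $K$ such that for every $L$ there is $C_L$ with the following property. If a word $w$ with $|w|\le L$ represents $h\in\hG_Y$, then $h$ is represented by a word $w'$ with
\[
|w'|\le K(|h|_Y+1)\qquad\text{and}\qquad\wt(w')\le\wt(w)+C_L .
\]
\end{lemma}

\begin{proof}
It suffices to take a sequence of words $w$ of length at most $L$ and to find $w'$ with $|w'|\le K(|h|_Y+1)$ and $\wt(w')\preceq\wt(w)$. Choose a reduced expression $h=f_1\cdots f_kg$ of cost $\preceq\wt(w)$. By \eqref{Eq:Relative}, $m=|h|_Y$ is finite. Let $c=v_0,\dots,v_m=hc$ be a geodesic in $\calC(Y)$.

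\smallskip\noindent\emph{Sorting.}
By Lemma~\ref{Lem:Reduced}, $d_{Q_i}(1,x_k)$ is infinite. The curves $c$ and $x_k^{-1}hc=gc$ are standard, so (F2) shows that some $v_j$ does not cut $Q_i$. Let $j(i)$ be the least such $j$.

Suppose $j(i)>j(i+1)$. We claim that $W_i$ and $W_{i+1}$ are disjoint. If not, they overlap. All of $v_0,\dots,v_{j(i+1)}$ cut $Q_i$, and the last of them is disjoint from $\partial Q_{i+1}$. By (F2), $d_{Q_i}(1,\partial Q_{i+1})$ is finite. So is $d_{Q_i}(\partial Q_{i+1},x_i)=d_{W_i}(\partial W_{i+1},1)$. Thus $d_{Q_i}(1,x_i)$ is finite, contrary to Lemma~\ref{Lem:Reduced}(2). This proves the claim. After finitely many exchanges, we may therefore assume that $j(i)$ is nondecreasing.

\smallskip\noindent\emph{Merging.}
Consider the block $f_a\cdots f_b$ of all factors with $j(i)=j$, if it is nonempty. The curve $u=x_{a-1}^{-1}v_j$ does not cut $W_a$, so it is fixed by $f_a$. Continuing in this way, we see that $u$ cuts none of $W_a,\dots,W_b$ and that $x_bu=x_{a-1}u=v_j$.

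We claim that there is a standard vertex $u'$ of $\calC(Y)$, within distance $2$ of $u$, that cuts none of $W_a,\dots,W_b$. If $j=0$, take $u'=u=c$. Suppose $j>0$. Since the $W_i$ are standard, almost every term of the sequence $u$ cuts none of them, and we let $u'$ be one such term. The domain $W_a$ is cut by $v_0$ after translation by $x_{a-1}$, so it is not a boundary annulus of $Y$. Hence some curve of $\partial W_a$ is a vertex of $\calC(Y)$, and this vertex is disjoint from or equal to each of $u$ and $u'$. This proves the claim.

Choose a standard $t_j\in G_Y$ with $t_j^{-1}u'\in\calC_0$. Each of $W_a,\dots,W_b$ lies in a member of $\calD(u')$, and the groups of these members commute. Collecting factors and using (L1) and (L2), we obtain
\[
f_a\cdots f_b=t_j\,P_j\,t_j^{-1},
\]
where $P_j$ is a word with at most $K_1$ letters, whose weight is $\preceq$ the cost of the block. Also, both $x_{a-1}t_jc$ and $x_bt_jc$ are within $K_1$ of $v_j$. Here $K_1$ depends only on $Y$, $c$ and $\calC_0$.

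\smallskip\noindent\emph{Counting.}
If there are no blocks, then $h$ is standard and \eqref{Eq:Relative} applies directly. Otherwise let $j_1<\dots<j_r$ be the indices of the nonempty blocks, so that $r\le m+1$ and
\[
h=t_{j_1}\,P_{j_1}\,(t_{j_1}^{-1}t_{j_2})\,P_{j_2}\cdots P_{j_r}\,(t_{j_r}^{-1}g).
\]
The $r+1$ connecting elements move $c$ by at most $j_1+K_1$, by at most $j_{s+1}-j_s+2K_1$, and by at most $m-j_r+K_1$ respectively. Spell them using \eqref{Eq:Relative}. They are standard, so this adds a finite weight. The resulting word has at most $K(m+1)$ letters, where $K$ depends only on $K_0$ and $K_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Lengths}]
Recall that in a hyperbolic space, a path whose subpaths of length at most $L$ are quasi-geodesics with given constants is a global quasi-geodesic, once $L$ is large in terms of those constants \cite[Chapter 3]{CDP}. Choose such an $L$ for the space $\calC(Y)$ and the constants $K_0$ and $K+1$. Then choose an even integer $R\ge\max\{C_L,2\}$. For $h\in\hG_Y$ define
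\[
\ell_Y(h)=\min\{R|w|+\wt(w) : w\text{ represents }h\},
\]
and call a word \emph{optimal} if it realizes this minimum.

This length is realized by a graph $X_Y$. Begin with the vertex set $\hG_Y$, and put $o_Y=1$. Attach a path of length $R$ from $h$ to $hb$ for each $h$ and each $b\in\calB$. For each $W\in\calW$, add the graph $\hG_Y\times_{G_W}X_W$, which has one copy of $X_W$ for each coset of $G_W$, and join each $h$ to $[h,o_W]$ by a path of length $R/2$. The result is connected and locally finite, and $\hG_Y$ and $G_Y$ act on it freely and cocompactly. A shortest excursion from $h$ to $hf$ through a copy of $X_W$ has length $R+\ell_W(f)$. So $d(1,h)=\ell_Y(h)$.

Subwords of optimal words are optimal. If $w$ is an optimal word for $h$ and $|w|\le L$, Lemma~\ref{Lem:Rearrange} gives $R|w|\le RK(|h|_Y+1)+C_L$, and so $|w|\le (K+1)(|h|_Y+1)$. By the choice of $L$:
\begin{equation}\label{Eq:Shadow}
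\begin{gathered}
\text{the images of $c$ under the prefixes of an optimal word}\\
\text{form a uniform quasi-geodesic in $\calC(Y)$, parametrized by the number of letters.}
\end{gathered}
\end{equation}
In particular, if $d_Y(1,f)$ is finite, an optimal word for $f$ has bounded length. It gives an expression of cost $\preceq\ell_Y(f)$, whose standard factor lies in $G_Y$ because all the other terms do. This is (L3).

A proper subdomain $W$ lies in $tV$ for some $V\in\calW$ and $t\in G_Y$. For $f\in G_W$ we have $\ell_Y(f)\le2\ell_Y(t)+R+\ell_V(t^{-1}ft)$, so (L2) follows from the induction hypothesis.

We carry out this construction for one domain $Y$ in each $G$--orbit. For each other domain $Y'$ in the orbit, we transport $X_Y$ by one chosen element taking $Y$ to $Y'$. Then (L1) reduces to the case $gY=Y$. In that case $g$ acts on $G_Y$ as some $\hat g\in\hG_Y$ does, and conjugation by $\hat g$ changes $\ell_Y$ by at most $2\ell_Y(\hat g)$. Properties (L2) and (L3) pass to $Y'$ by (L1).
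\end{proof}

\section{Strong contraction in the graph $X$}\label{Sec:Contract}

Let $X=X_S$, with its metric $d$. The group $G=\hG_S$ acts freely and cocompactly on $X$, and we regard $G$ as a set of vertices of $X$. The \emph{shadow} of $x\in G$ is $\Upsilon(x)=xc\in\calC(S)$. Any other vertex is given the shadow of a nearest point of $G$. Each copy of $X_W$ has a uniformly bounded shadow. A geodesic of $X$ spells an optimal word, apart from an initial and a terminal part with bounded shadows. So \eqref{Eq:Shadow} gives the following.

\begin{corollary}\label{Cor:Shadow}
Shadows of geodesics of $X$ are uniform re-parametrized quasi-geodesics.
\end{corollary}

Call $A\subset G$ \emph{$\kappa$--cobounded} if it is the image of a $(\kappa,\kappa)$--quasi-geodesic and $d_Q(a,a')\le\kappa$ for all $a,a'\in A$ and all domains $Q\ne S$. A Morse quasi-geodesic is $\kappa$--cobounded, with $\kappa$ depending only on its Morse gauge and its constants \cite{DT,ABD}. Cyclic pseudo-Anosov subgroups are Morse \cite{Be}. By (F1), the shadow map is a quasi-isometric embedding on a cobounded set $A$. Let $\Pi(x)$ be a point of $A$ whose shadow is closest to $\Upsilon(x)$.

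\begin{lemma}\label{Lem:Cut}
For every $\kappa$ there are $E_0$ and $E_1$ with the following property. Let $A$ be $\kappa$--cobounded and let $x,y\in G$. Suppose that $z\in A$ lies between $\Pi(x)$ and $\Pi(y)$, at distance at least $E_0$ from both. Then
\[
d(x,y)\ge d(x,z)+d(z,y)-E_1 .
\]
\end{lemma}

\begin{proof}
Consider the vertices of $G$ along an optimal word from $x$ to $y$. By \eqref{Eq:Shadow} and hyperbolicity, if $E_0$ is large their shadows pass within some $\kappa_1=\kappa_1(\kappa)$ of the shadow of every point of $A$ between $\Pi(x)$ and $\Pi(y)$. Fix $\rho$ large compared with $\kappa$ and $\kappa_1$. If $E_0$ is large enough, we can choose points $a,a'\in A$ between $\Pi(x)$ and $\Pi(y)$, on either side of $z$ and boundedly far from it, whose shadows are at least $\rho$ apart. Let $x'$ and $y'$ be vertices along the word whose shadows are within $\kappa_1$ of $\Upsilon(a)$ and $\Upsilon(a')$ respectively. We label them so that $x'$ comes first. By \eqref{Eq:Shadow}, the subword from $x'$ to $y'$ has bounded length.

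It is enough to bound $d(x',z)+d(z,y')-d(x',y')$. Take any sequence of such configurations and translate it so that $x'=1$. Choose a reduced expression $y'=f_1\cdots f_kg$ of cost $\preceq d(x',y')$, with $x_i$ and $Q_i$ as before.

Call a proper domain $Q$ \emph{early} if a curve of $\partial Q$ is within $\kappa_1+2$ of $\Upsilon(a)$, and \emph{late} if such a curve is within $\kappa_1+2$ of $\Upsilon(a')$. Since $\rho$ is large, no domain is both, and every early domain overlaps every late one. By (F2) and coboundedness,
\begin{equation}\label{Eq:Early}
\begin{gathered}
d_Q(x',a)\text{ and }d_Q(x',z)\text{ are finite if $Q$ is not early,}\\
d_Q(z,y')\text{ is finite if $Q$ is not late.}
\end{gathered}
\end{equation}
By Lemma~\ref{Lem:Reduced}, $d_{Q_i}(x',y')$ is infinite. So each $Q_i$ is early or late.

Suppose that $Q_i$ is late and $Q_{i+1}$ is early. Apply (F2) to a short geodesic from $\Upsilon(a)$ to $\partial Q_{i+1}$, and use \eqref{Eq:Early}. This shows that $d_{Q_i}(1,\partial Q_{i+1})$ is finite. Since $d_{Q_i}(\partial Q_{i+1},x_i)$ is also finite, we contradict Lemma~\ref{Lem:Reduced}(2). Hence there is $e$ such that $Q_i$ is early exactly when $i\le e$.

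We claim that $x_e^{-1}z$ is standard. By (F4), $d_S(x_e,z)$ is finite. Let $Q$ be any sequence of proper domains. Then $\partial Q$ is at distance more than $\kappa_1+4$ from one of $\Upsilon(a)$ and $\Upsilon(a')$. In the first case, $Q$ is not early and is not a subdomain of an early domain. So $d_Q(x',x_e)$ is finite by (F4), and $d_Q(x',z)$ is finite by \eqref{Eq:Early}. In the second case, $d_Q(x_e,y')$ and $d_Q(z,y')$ are finite for the same reasons. Either way $d_Q(x_e,z)$ is finite, and the claim follows from (F1).

By the claim and (L2),
\[
d(x',z)+d(z,y')\preceq\sum_{i\le e}\ell_{W_i}(f_i)+\sum_{i>e}\ell_{W_i}(f_i)\preceq d(x',y').
\]
The sequence was arbitrary, so the required bound exists.
\end{proof}

\begin{proposition}\label{Prop:X}
Every Morse quasi-geodesic in $X$ is strongly contracting, with a constant depending only on its Morse gauge and its quasi-geodesic constants.
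\end{proposition}

\begin{proof}
Let $A$ be $\kappa$--cobounded, and suppose that $\Pi(x)$ and $\Pi(y)$ are far apart. Apply Lemma~\ref{Lem:Cut} to $x,y$ and a point $z$ boundedly close to $\Pi(x)$. Then apply it to $z,y$ and a point boundedly close to $\Pi(y)$. We obtain $E=E(\kappa)$ such that
\begin{equation}\label{Eq:Add}
d(\Pi (x),\Pi (y))\ge E\ \Longrightarrow\ d(x,y)\ge d(x,\Pi (x))+d(\Pi (x),\Pi (y))+d(\Pi (y),y)-E .
\end{equation}
This statement survives bounded changes of $x$, $y$, $\Pi$ and $A$, at the price of increasing $E$. So it holds for all points of $X$ and for every Morse quasi-geodesic $A$.

Suppose $d(x,y)\le d(x,A)$. Since $d(x,A)\le d(x,\Pi(x))$, \eqref{Eq:Add} gives $d(\Pi(x),\Pi(y))\le E$. Thus $\Pi$ has bounded image on every ball disjoint from $A$. The map $\Pi$ moves points of $A$ a bounded amount. So taking $y$ to be a point of $A$ closest to $x$ shows that $\Pi$ is boundedly close to the closest point projection.
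\end{proof}

\section{From $X$ to a Cayley graph}\label{Sec:Cayley}

We use the following characterization from \cite[\S2]{ACT}. A map $\Pi$ from a geodesic space to a subset $A$ is \emph{$E$--constricting} if it moves points of $A$ by at most $E$ and, whenever $d(\Pi(x),\Pi(y))>E$, every geodesic from $x$ to $y$ passes within $E$ of both $\Pi(x)$ and $\Pi(y)$. A set is strongly contracting if and only if it admits a constricting map, and the constants control one another. In that case the closest point projection is constricting, coarsely well defined and coarsely Lipschitz.

Let $\Gamma$ be a finite index subgroup of $G$. Its maximal finite normal subgroup $Z$ acts trivially on $\calC(S)$. Replace $\Gamma$ by $\Gamma/Z$ and $X$ by $X/Z$. Distances change by a bounded amount and geodesics lift to geodesics, so Corollary~\ref{Cor:Shadow}, the estimate \eqref{Eq:Add} and Proposition~\ref{Prop:X} still hold. Given a generating set of $\Gamma/Z$, its full preimage together with $Z$ generates $\Gamma$, and the distance between two elements with distinct images equals the distance between those images. It therefore suffices to prove Theorem~\ref{Thm:All} when $Z$ is trivial.

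Let $o_0,\dots,o_m$ represent the $\Gamma$--orbits of vertices of $X$.

\begin{lemma}\label{Lem:Segments}
There is $E$ such that, for all large $N$, there are $t_1,\dots,t_m\in\Gamma$ and geodesics $\sigma_i$ in $X$ from $o_i$ to $t_io_0$ with the following properties.
\begin{enumerate}
\item Each $\sigma_i$ has length at least $N/E$, and the closest point projection to it is $E$--constricting.
\item If $(g,i)\ne(g',j)$, the projection of $g'\sigma_j$ to $g\sigma_i$ has diameter at most $E\log N$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\Gamma$ is acylindrically hyperbolic and has no nontrivial finite normal subgroup. By \cite[Theorem 6.14 and Proposition 4.33]{DGO}, it contains a hyperbolically embedded free subgroup $F$ of rank two, and $F$ is malnormal. By \cite{Si}, $F$ is a Morse subgroup. So geodesics in its Cayley tree give uniformly Morse quasi-geodesics in $X$.

Choose reduced words $t_1,\dots,t_m\in F$ of length $N$ such that no word of length $C\log N$ occurs in two different places among the $t_i^{\pm1}$. Random words have this property, for a constant $C$ independent of $N$. Each $\sigma_i$ is uniformly Hausdorff close to the image of the tree segment $[1,t_i]$. So (1) follows from Proposition~\ref{Prop:X}.

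Suppose that the projection in (2) has a large diameter $\lambda$. By constriction, the segments $g[1,t_i]$ and $g'[1,t_j]$ come boundedly close at two places whose distance is comparable to $\lambda$. By malnormality, neighborhoods of a fixed radius of distinct cosets of $F$ intersect in sets of uniformly bounded diameter. Hence $gF=g'F$. The two segments then lie in one tree and share a subsegment of length comparable to $\lambda$. By the choice of the $t_i$, we get $\lambda=O(\log N)$.
\end{proof}

Put $t_0=1$ and define an equivariant map from the vertices of $X$ onto $\Gamma$ by $P(go_i)=gt_i$. The set
\[
\calT=\{P(u)^{-1}P(v) : u\text{ and }v\text{ are adjacent in }X\}\setminus\{1\}
\]
is finite, and it generates $\Gamma$ because $X$ is connected.

Form $X^+$ from $X$ by adding an edge of length zero from $go_i$ to $gt_io_0$, for each $g\in\Gamma$ and $i\ge1$. We call this edge a \emph{jump}, and $g\sigma_i$ its \emph{segment}. The fibers of $P$ are exactly the vertex sets of the stars formed by the jumps. So the Cayley graph of $\calT$ is obtained from $X^+$ by collapsing the jumps and discarding loops and multiple edges. Each $\calT$--geodesic lifts to a shortest path in $X^+$ that uses no jump twice. We call such a path \emph{taut}. Subpaths of taut paths are taut.

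We continue to write $d$ for the metric of $X$. The following argument is a variant of the one for Yang's admissible paths \cite{Ya1}.

\begin{lemma}\label{Lem:Jumps}
If $N$ is large enough, the following holds. If $\gamma$ is a taut path from $x$ to $y$, then every $X$--geodesic from $x$ to $y$ passes within $E$ of the segment of each jump of $\gamma$.
\end{lemma}

\begin{proof}
Constants in $O(\cdot)$ are independent of $N$ and $\gamma$. Write $\gamma=p_0e_1p_1\cdots e_lp_l$, where the $e_k$ are jumps and the $p_k$ are $X$--geodesics, possibly trivial. Let $\tau_k$ be the segment of $e_k$, running from $\tau_k^-$ to $\tau_k^+$, and let $\pi_k$ be the closest point projection to it. Let $\alpha_k$ be the image under $\pi_k$ of the initial point of $p_{k-1}$, and $\beta_k$ the image of the terminal point of $p_k$.

By constriction, $p_{k-1}$ passes within $O(1)$ of $\alpha_k$, and $p_k$ passes within $O(1)$ of $\beta_k$. The part of $\gamma$ between these two places is no longer than an $X$--geodesic with the same endpoints. Thus
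\[
d(\alpha_k,\tau_k^-)+d(\tau_k^+,\beta_k)\le d(\alpha_k,\beta_k)+O(1).
\]
Together with the triangle inequality for $d(\tau_k^-,\tau_k^+)$, this gives
\begin{equation}\label{Eq:Progress}
d(\alpha_k,\beta_k)\ge\frac N{2E}-O(1).
\end{equation}

We show by downward induction on $k$ that $d(\pi_k(y),\beta_k)\le E\log N+C$, for a constant $C$ independent of $k$ and $N$. For $k=l$ the two points agree. Let $k<l$ and put $v=\pi_k(y)$. Both $v$ and the initial point of $p_k$ lie on $\tau_k$, so by Lemma~\ref{Lem:Segments}(2) the point $\pi_{k+1}(v)$ is within $E\log N$ of $\alpha_{k+1}$. By \eqref{Eq:Progress} and the induction hypothesis, $d(\pi_{k+1}(v),\pi_{k+1}(y))>E$ when $N$ is large. So a geodesic from $y$ to $v$ contains a point $u$ within $E$ of $\tau_{k+1}$. As $v$ is a point of $\tau_k$ closest to $u$, it lies within a constant $C=C(E)$ of $\pi_k(\tau_{k+1})$. That set contains $\beta_k$ and has diameter at most $E\log N$. This completes the induction.

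By symmetry, $d(\pi_k(x),\alpha_k)\le E\log N+C$. So \eqref{Eq:Progress} gives $d(\pi_k(x),\pi_k(y))>E$ for large $N$, and the lemma follows by constriction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:All}]
Fix $N$ as in Lemma~\ref{Lem:Jumps}. Constants may now depend on $N$. The map $P$ is a quasi-isometry, so bounded distances in $X$ and in the Cayley graph correspond. By the lemma there is $H$ such that both endpoints of each jump of a taut path are within $H$ of every $X$--geodesic joining the ends of the path.

(1) Let $\gamma$ be a taut path from $x$ to $y$, and let $w$ be a vertex of $\gamma$. Then $w$ lies on an $X$--geodesic whose ends are within $H$ of an $X$--geodesic from $x$ to $y$. By Corollary~\ref{Cor:Shadow} and hyperbolicity, $\Upsilon(w)$ is uniformly close to a geodesic from $\Upsilon(x)$ to $\Upsilon(y)$. The same holds for every subpath of $\gamma$, and consecutive vertices of $\gamma$ have boundedly close shadows. So the shadow of $\gamma$ follows a geodesic with bounded backtracking. It is therefore a uniform re-parametrized quasi-geodesic.

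(2) Let $A$ be a Morse quasi-geodesic in $\Gamma$, identified with $Ao_0\subset X$. By Proposition~\ref{Prop:X}, the closest point projection $\Pi$ to $A$ in $X$ is $E_A$--constricting for some $E_A$. Choose $\lambda$ so that $\Pi$ changes by at most $\lambda$ across an edge, across a jump, and between points at distance at most $H$. Put $\Theta=2E_A+\lambda+1$.

Let $\gamma$ be a taut path from $x$ to $y$ with $d(\Pi(x),\Pi(y))\ge3\Theta$. Let $v$ be the first vertex of $\gamma$ with $d(\Pi(x),\Pi(v))\ge\Theta$. This distance is then at most $\Theta+\lambda$. Let $u$ be the initial vertex of the maximal jump-free subpath of $\gamma$ containing $v$. There are two cases.

If $d(\Pi(u),\Pi(v))>E_A$, then this subpath, being an $X$--geodesic, passes within $E_A$ of $\Pi(v)$.

Otherwise $u\ne x$, so $u$ is an endpoint of a jump. It is within $H$ of a point $u'$ on an $X$--geodesic $[x,y]$. We have $d(\Pi(u'),\Pi(v))\le E_A+\lambda$, so $\Pi(u')$ is more than $E_A$ from both $\Pi(x)$ and $\Pi(y)$. Hence both $[x,u']$ and $[u',y]$ pass within $E_A$ of $\Pi(u')$, and so $d(u',\Pi(u'))\le3E_A$.

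In both cases $\gamma$ passes boundedly close to $\Pi(x)$. By symmetry it also passes boundedly close to $\Pi(y)$. Thus $\Pi$ induces a constricting map to $A$ in the Cayley graph of $\calT$, with a constant depending only on $E_A$ and the fixed data. So $A$ is strongly contracting with respect to $\calT$.
\end{proof}

\begin{thebibliography}{ACGH}

\bibitem[ABD]{ABD} C. Abbott, J. Behrstock and M. G. Durham, \emph{Largest acylindrical actions and stability in hierarchically hyperbolic groups}, Trans. Amer. Math. Soc. Ser. B 8 (2021).

\bibitem[ACGH]{ACGH} G. Arzhantseva, C. Cashen, D. Gruber and D. Hume, \emph{Negative curvature in graphical small cancellation groups}, Groups Geom. Dyn. 13 (2019).

\bibitem[ACT]{ACT} G. Arzhantseva, C. Cashen and J. Tao, \emph{Growth tight actions}, Pacific J. Math. 278 (2015).

\bibitem[Be]{Be} J. Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. 10 (2006).

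\bibitem[BBF]{BBF} M. Bestvina, K. Bromberg and K. Fujiwara, \emph{Stable commutator length on mapping class groups}, Ann. Inst. Fourier 66 (2016).

\bibitem[CW]{CW} M. Calvez and B. Wiest, \emph{Morse elements in Garside groups are strongly contracting}, Algebr. Geom. Topol. 24 (2024).

\bibitem[Ch]{Ch} I. Choi, \emph{Counting pseudo-Anosovs as weakly contracting isometries}, arXiv:2408.00603.

\bibitem[CLM]{CLM} M. Clay, C. Leininger and J. Mangahas, \emph{The geometry of right-angled Artin subgroups of mapping class groups}, Groups Geom. Dyn. 6 (2012).

\bibitem[CDP]{CDP} M. Coornaert, T. Delzant and A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem[DGO]{DGO} F. Dahmani, V. Guirardel and D. Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017).

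\bibitem[DMZ]{DMZ} L. Ding, D. Mart\'inez-Granado and A. Zalloum, \emph{Growth tightness and genericity for word metrics from injective spaces}, arXiv:2407.02378.

\bibitem[DY1]{DY1} L. Ding and W. Yang, \emph{Sublinear projection tracking in acylindrically hyperbolic groups}, arXiv:2607.25555.

\bibitem[DY2]{DY2} L. Ding and W. Yang, \emph{Growth gaps and exponential genericity in acylindrically hyperbolic groups}, arXiv:2607.25578.

\bibitem[DR]{DR} M. Duchin and K. Rafi, \emph{Divergence of geodesics in Teichm\"uller space and the mapping class group}, Geom. Funct. Anal. 19 (2009).

\bibitem[DT]{DT} M. G. Durham and S. Taylor, \emph{Convex cocompactness and stability in mapping class groups}, Algebr. Geom. Topol. 15 (2015).

\bibitem[EK]{EK} H. Endo and D. Kotschick, \emph{Bounded cohomology and non-uniform perfection of mapping class groups}, Invent. Math. 144 (2001).

\bibitem[FM]{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

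\bibitem[LP]{LP} C. Labru\`ere and L. Paris, \emph{Presentations for the punctured mapping class groups in terms of Artin groups}, Algebr. Geom. Topol. 1 (2001).

\bibitem[MM1]{MM1} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. 138 (1999).

\bibitem[MM2]{MM2} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves II: Hierarchical structure}, Geom. Funct. Anal. 10 (2000).

\bibitem[RV]{RV} K. Rafi and Y. Verberne, \emph{Geodesics in the mapping class group}, Algebr. Geom. Topol. 21 (2021), 2995--3017.

\bibitem[Si]{Si} A. Sisto, \emph{Quasi-convexity of hyperbolically embedded subgroups}, Math. Z. 283 (2016).

\bibitem[SZ]{SZ} A. Sisto and A. Zalloum, \emph{Morse subsets of injective spaces are strongly contracting}, arXiv:2208.13859.

\bibitem[Ya1]{Ya1} W. Yang, \emph{Growth tightness for groups with contracting elements}, Math. Proc. Cambridge Philos. Soc. 157 (2014).

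\bibitem[Ya2]{Ya2} W. Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. IMRN (2019).

\end{thebibliography}

\end{document}
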